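\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}

\title[The golden ratio as a critical exponent]{The critical exponent for the wave equation with nonlinearity $|u_t|^p$ in five space dimensions is the golden ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $u_{tt}-\Delta u=|u_t|^p$ with small, smooth, compactly supported data and no symmetry assumption. We prove that in space dimension five the critical exponent is $p_*=(1+\sqrt5)/2$, rather than the value $3/2$ predicted by Glassey. For every $n\ge5$ and $1+2/(n-1)<p<p_*$, we construct arbitrarily small data whose solution blows up in finite time and has no continuation, even as a weak solution. For $n=5$ and $p>p_*$, all small data give global solutions. The new exponent is due to plane singularities created by the nonlinearity at the zeros of $u_t$.
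\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the critical exponent for global small data solutions to
\begin{equation}\label{eq:CP}
\begin{cases}
u_{tt}-\Delta u=|u_t|^p, & t>0,\ x\in\R^n,\\
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x).
\end{cases}
\end{equation}
D'Abbicco and Fujiwara \cite{DF} attach to an equation $Lu=|\pa_t^\ell u|^p$ an exponent computed from the scaling of $L$, and prove nonexistence up to that exponent by a test function method. Their exponent is sharp for several damped and dispersive models. The wave operator is the basic case in which it is not. For \eqref{eq:CP} their formula gives $1+1/n$, whereas Glassey \cite{G} conjectured the value
\[ p_G=1+\frac2{n-1}. \]
Blow-up for $p\le p_G$ is known in all dimensions \cite{J,Sc,Z}. Global existence for $p>p_G$ was proved for $n=2,3$ in \cite{HT,Tz}, following \cite{Si}, and for radial data in higher dimensions in \cite{HWY} (see also \cite{HJLW}). For general data in higher dimensions, where the nonlinearity has very little smoothness, the problem is listed as open in \cite{DW}.

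We show that this lack of smoothness changes the answer, and we find the true threshold in the first dimension in which it does so. The threshold is
\[ p_*=\frac{1+\sqrt5}2,\qquad\text{the positive root of } p(p-1)=1. \]
Note that $p_*>p_G$ exactly when $n\ge5$.

Here is a heuristic explanation. If $u_t$ has size $\eps$ and vanishes on a piece of the hyperplane $x_1=t$, then the nonlinearity emits a plane wave with profile $\eps^p|x_1-t|^p$. Its component at frequency $N$ has amplitude $\eps^pN^{-p}$ and stays collimated up to time $N$. So $u_t$ decays no faster than $t^{-p}$, whatever the dimension, and $\|u_t\|_{L^\infty}^{p-1}$ is integrable only if $p(p-1)>1$.

The main difficulty is to turn slow decay into blow-up. Diffraction and nonlinearity become important at the same time, and the fundamental solution is not positive. We shape the zero set of $u_t$ so that the emitted wave varies very slowly from one transversal scale to the next. Diffraction then acts as a friction, and $u_t$ follows the equation $\alpha'+p\alpha/t=\alpha^p$, whose positive solutions blow up when $p<p_*$.

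Several ideas come from earlier work. Blow-up by concentration along a light ray, for rough data, goes back to Lindblad \cite{L}; see also \cite{LW}. Loss of regularity at the zeros of a solution was proved for heat and Schr\"odinger equations in \cite{CDW}. Tao \cite{T} obtained blow-up from smooth data for wave systems in high dimensions by focusing. Our existence proof follows the local energy scheme of \cite{KSS,HWY}. It adds a Strichartz estimate with angular regularity, in the spirit of \cite{St}, and a composition theorem of Kateb \cite{K}.

The paper is arranged as follows:
\begin{itemize}
\item Section~\ref{sec:weak} defines solutions and gives a local obstruction to continuation;
\item Section~\ref{sec:prop} estimates the wave propagator in null coordinates;
\item Section~\ref{sec:limit} constructs a solution to a limit equation which meets the obstruction;
\item Section~\ref{sec:data} constructs the initial data;
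\item Sections~\ref{sec:proof} and~\ref{sec:global} prove Theorems~\ref{thm:blow} and~\ref{thm:global}.
\end{itemize}

Weak and strong solutions are defined in Section~\ref{sec:weak}. Strong solutions are unique and include the classical ones.

\begin{Definition}
A power $p$ is \emph{good} if, for all $u_0,u_1\in C_c^\infty(\R^n)$, the data $\eps(u_0,u_1)$ give a global strong solution for all small $\eps>0$. The \emph{critical exponent} $p_c(n)$ is the supremum of the powers which are not good.
\end{Definition}

\begin{Theorem}\label{thm:main}
We have $p_c(5)=(1+\sqrt5)/2$. More precisely, for $n=5$ every $p>p_*$ is good, and no $p\in(1,p_*)$ is good.
\end{Theorem}

This follows from \cite{Z} for $p\le p_G$ and from the next three statements.

\begin{Theorem}\label{thm:blow}
Let $n\ge5$ and $p_G<p<p_*$. There is a family $(u_0^\eps,u_1^\eps)$, $0<\eps\le\eps_0$, supported in the unit ball and bounded in $C^k$ for every $k$, with the following property. Suppose that $(u_0,u_1)=\eps(u_0^\eps,u_1^\eps)$ on $\{x_1\ge0\}$, and let
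\[ T_\eps=C\eps^{-\frac{p(p-1)}{1+p-p^2}}, \]
with $C$ independent of $\eps$. Then \eqref{eq:CP} has a $C^2$ solution on a union of backward light cones which is not the restriction of any weak solution on $(0,T_\eps)\times\R^n$. In particular, there is no strong solution on $[0,T_\eps]$.
\end{Theorem}

\begin{Corollary}\label{cor:dense}
Let $n\ge5$ and $p_G<p<p_*$. The data with no global strong solution are dense in $C_c^\infty\times C_c^\infty$. Moreover, there is a fixed pair $(u_0,u_1)\in C_c^\infty\times C_c^\infty$ such that $k^{-1}(u_0,u_1)$ has no global strong solution for any $k\in\mathbb N$.
\end{Corollary}

\begin{Theorem}\label{thm:global}
Let $n=5$ and $p>p_*$. There is $\varsigma<p+1/2$ such that all data which are small in $X^{\varsigma+1}\times X^\varsigma$ give a global strong solution. Here
\[ X^\varsigma=(1-\Delta-\Delta_{S^{n-1}})^{-\varsigma/2}L^2(\R^n). \]
The same holds if $n=6,7$ and $p>(n-2)/2$, and if $n\ge4$ and $p>\max\{p_G,(n-1)/2\}$.
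\end{Theorem}

\begin{Remark}
In particular $p_c(4)=p_G$, while $p_c(n)\ge p_*>p_G$ for all $n\ge5$. For such $n$ and $p_G<p<p_*$, the global radial solutions of \cite{HWY} with $C_c^\infty$ data are all unstable. We do not settle the case $p=p_*$, nor the exact value of $p_c(n)$ for $n\ge6$. Since uniqueness of weak solutions is not known, we make no claim about weak solutions which differ from the regular one where the latter exists.
\end{Remark}

\section{Test function and weak solutions}\label{sec:weak}

\begin{Definition}
A \emph{weak solution} is a solution in the sense of distributions with $u_t\in L^p_{\rm loc}$. A \emph{strong solution} on $[0,T]$ is a weak solution in $C([0,T],H^1)\cap C^1([0,T],L^2)$ which takes the initial data and satisfies $u_t\in L^{p-1}([0,T],L^\infty)$. It is \emph{global} if this holds for every $T$.
\end{Definition}

A \emph{past set} is a union of solid backward light cones, cut at the initial time. By the energy inequality on cones and Gronwall's lemma, strong solutions are unique, and a strong solution agrees with any $C^2$ solution on a past set which has the same data there.

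Until the end of Section~\ref{sec:proof} we assume $n\ge5$ and $p_G<p<p_*$, and we put
\[ d=n-1\ge4,\qquad \gamma=1+p-p^2\in(0,1). \]
Note that $p+1/4<2\le d/2$. Write $t=s-z$ and $x=(s+z,y)$, with $y\in\R^d$. After multiplying $u$ by a constant, the equation becomes the case $\kappa=1$ of
\begin{equation}\label{eq:null}
\Box u=|\alpha|^p,\qquad \Box=-\pa_s\pa_z-\Delta_y,\qquad \alpha=(\kappa\pa_s-\pa_z)u.
\end{equation}
This family is invariant under translations and under the scalings
\begin{equation}\label{eq:scal}
s=Ls',\quad z=hz',\quad y=\sqrt{Lh}\,y',\quad \alpha=L^{-\frac1{p-1}}\alpha',\quad \kappa'=\kappa h/L .
\end{equation}

Our obstruction is an instance of the test function method \cite{MP,DF}. Let
\[ \alpha_\infty(t)=((p-1)(2-t))^{-\frac1{p-1}},\quad Q=\{-1<t<2R,\ |x|<8R\},\quad Q^-=Q\cap\{t\le0\}. \]

\begin{Lemma}\label{lem:test}
There are $R,\eta_0>0$ such that, for $0\le\kappa\le\eta_0$, no distributional solution to \eqref{eq:null} in $Q$ with $\alpha\in L^p_{\rm loc}$ satisfies $|\alpha-\alpha_\infty|\le\eta_0$ on $Q^-$.
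\end{Lemma}

\begin{proof}
Let $X=\kappa\pa_s-\pa_z=(1+\kappa)\pa_t-(1-\kappa)\pa_{x_1}$. Then $\Box\alpha=X|\alpha|^p$, so
\begin{equation}\label{eq:weak}
\iint\big(\alpha\,\Box\Phi+|\alpha|^pX\Phi\big)\,dx\,dt=0,\qquad\Phi\in C_c^2(Q).
\end{equation}
Take $\Phi=\vartheta(t)\Psi_+^k$, where $\Psi=1-t/R-|x|^2/(4R)^2$, $k=p'+3$, and $\vartheta$ is a smooth cutoff equal to $0$ for $t\le-1/2$ and to $1$ for $t\ge-1/4$.

For $t\ge0$ we have $-X\Phi\gtrsim R^{-1}\Psi_+^{k-1}$ and $|\Box\Phi|\lesssim R^{-2}\Psi_+^{k-2}$. By Young's inequality, the part $t>0$ of \eqref{eq:weak} is at most $CR^{n-p'}$.

If $\alpha=\alpha_\infty$ and $\kappa=0$, an integration by parts using $\alpha_\infty'=\alpha_\infty^p$ shows that the part $t<0$ equals
\[ \alpha_\infty(0)\int\Phi_t(0,x)\,dx=-cR^{n-1}. \]
Fix $R$ so that $cR^{n-1}>2CR^{n-p'}$. For small $\eta_0$, the left side of \eqref{eq:weak} is then negative.
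\end{proof}

\section{The propagator and its action on symbols}\label{sec:prop}

We work on past sets contained in $\{s>0,\ z>0\}$, and we put
\[ r=1+sz+|y|^2,\qquad w=z+\frac{|y|^2}{4s}. \]
The past of $(s,z,y)$ is the closure of the set where $s'<s$ and $z'\ge z+|y-y'|^2/(4(s-s'))$. Thus $s$, $-z$ and $-w$ are nondecreasing toward the future. For every $F$, the function $s^{-d/2}F(w)$ solves the free wave equation; these are Bateman's solutions \cite{B}.

Let $D=-\pa_z$ and $D^{-\nu}f(z)=\Gamma(\nu)^{-1}\int_0^\infty\varrho^{\nu-1}f(z+\varrho)\,d\varrho$. Put $J=D^{-1}$, and $D^{d/2}=D^{d/2-k}D^k$ with $k=[d/2]+1$. Define
\begin{align}
U(s)f(z,y)&=(4\pi s)^{-\frac d2}\int(D^{\frac d2}f)\Big(z+\frac{|y-y'|^2}{4s},y'\Big)\,dy'\label{eq:U}\\
&=\pi^{-\frac d2}\int(D^{\frac d2}f)(z+|\xi|^2,y+2\sqrt s\,\xi)\,d\xi.\nonumber
\end{align}
On functions $e^{-\lambda z}f(y)$ this is the heat semigroup $e^{s\Delta_y/\lambda}$. Hence $U$ is the semigroup of $\pa_s\phi=J\Delta_y\phi$. This follows by Laplace transform for test functions, and by approximation for the functions below. Put
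\[ Kf(s)=\int_0^sU(s-s')f(s')\,ds',\qquad K_\kappa f=Kf+\kappa J\pa_sKf. \]
If $f$ is smooth and vanishes for small $s$ and for large $z$, then $u=JKf$ satisfies $\Box u=f$ and $(\kappa\pa_s-\pa_z)u=K_\kappa f$. The value of $K_\kappa f$ at a point depends only on $f$ in the past of that point.

\begin{Lemma}\label{lem:avg}
Let $\varphi>0$ be nonincreasing, with $r^\nu\varphi(r)$ nondecreasing for some $\nu<d/2$. For $a\ge1$, the mean of $\varphi(a+|y'|^2)$ over $|y'-y|^2\le\varrho$ is at most $C\varphi(a+\varrho+|y|^2)$. Consequently, for $e>0$ and $0\le s'<s$,
\begin{equation}\label{eq:basic}
(s-s')^{-\frac d2}\int\Big(z+\frac{|y-y'|^2}{4(s-s')}\Big)^{-\frac d2-e}\varphi(1+s'z+|y'|^2)\,dy'\lesssim z^{-e}\varphi(r).
\end{equation}
\end{Lemma}

\begin{proof}
If $a+|y|^2\ge16\varrho$, the two arguments of $\varphi$ are comparable. Otherwise $|y'|^2\le25\varrho$ and $\varphi(a+|y'|^2)\lesssim(\varrho/|y'|^2)^\nu\varphi(a+\varrho+|y|^2)$, and we use $2\nu<d$. For \eqref{eq:basic}, sum over $\varrho=2^j(s-s')z$, $j\ge0$.
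\end{proof}

Fix $\gamma_0=\gamma/40$ and $\theta\in(p-\gamma_0,p)$ with $\theta>1$ and $\theta\ne3/2$. Let
\[ \pi_e=(sz)^{-e}(sz/r)^{\min\{e,\theta\}}. \]
Then $r^{-e}\le\pi_e\le(sz)^{-e}$ and $\pi_e\pi_{e'}\le\pi_{e+e'}$.

\begin{Definition}
We write $f\in\cS(W)$ if, for all $a,i,b$,
\begin{equation}\label{eq:S}
|\pa_z^a(\kappa\pa_s)^i\pa_y^bf|\le C_{aib}\,W\,s^{a+i}\pi_e,\qquad e=a+i+|b|/2.
\end{equation}
For a family of functions, $f\in o(1)\cS(W)$ means that each $C_{aib}$ tends to zero. A function $\Omega(r)>0$ is \emph{admissible} if $r^{d/2-p}\Omega$ is nondecreasing and $r^m\Omega$ is nonincreasing for some fixed $m>0$.
\end{Definition}

We have $\cS(W_1)\cS(W_2)\subset\cS(W_1W_2)$. If $f\in\cS(W)$ and $f\gtrsim W$, then $f^q\in\cS(W^q)$ for all real $q$.

Suppose that $W=Es^{-p}\Omega(r)$, with $\Omega$ admissible and $E$ nonincreasing in $z$, and that the derivatives of $f$ vanish at $z=\infty$. Then it suffices to check \eqref{eq:S} for $a\ge2$. Indeed, splitting the integral at $sz'=r$ and using $2\theta\notin\mathbb N$, we get
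\begin{equation}\label{eq:int}
s\int_z^\infty\Omega\,\pi_e\,dz'\lesssim\Omega\,\pi_{e-1},\qquad e\in\tfrac12\mathbb N,\ e\ge1.
\end{equation}

\begin{Lemma}\label{lem:K}
Let $M=s^{-p}\Omega(r)$ with $\Omega$ admissible, and let $E\ge0$ be nondecreasing toward the future. Let $f\in\cS(s^{\gamma_0-1}EM)$, with $f=0$ for small $s$ if $\kappa>0$. Then $Kf$ and $K_\kappa f$ belong to $\cS(s^{\gamma_0}EM)$. The bounds for $Kf$ with $|b|\le k+1$ use only the bounds for $f$ with $|b|\le k$.
\end{Lemma}

\begin{proof}
Let $\varphi=r^{-\theta}\Omega$, which satisfies Lemma~\ref{lem:avg}. For $a\ge2$ the hypothesis reads
\[ |\pa_z^a(\kappa\pa_s)^i\pa_y^bf|\lesssim E\,s^{\gamma_0-1+\theta-p}\varphi(r)\,z^{\theta-a-i}(sz)^{-|b|/2}, \]
and $D^{d/2}$ adds a factor $z^{-d/2}$. All derivatives commute with $K$. Alternatively, a derivative in $y$ may be put on the kernel in \eqref{eq:U}, where it costs $((s-s')z)^{-1/2}$.

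For $s'\le s/2$ we put all the $y$-derivatives on the kernel. For $s'\ge s/2$ we put at most one there. We bound $E$ by its value at $(s,z,y)$, apply \eqref{eq:basic}, and integrate in $s'$, using $\gamma_0+\theta-p>0$. This gives the bounds for $Kf$. By \eqref{eq:int}, the operator $\kappa J\pa_s$ preserves the class.
\end{proof}

\section{The limit equation}\label{sec:limit}

In this section $\kappa=0$. For $0<m\le1/4$ let
\[ \Theta_\chi(\zeta,y)=\int(4\zeta+|y-y'|^2)^{p-\frac d2}\chi(y')\,dy',\qquad \chi_m(y)=\frac{2m}{|S^{d-1}|}\langle y\rangle^{-2p-2m}, \]
and $\Theta_m=\Theta_{\chi_m}$. Unless we say otherwise, these functions are evaluated at $\zeta=sz$. Then $s^{-p}\Theta_\chi$ is a superposition of Bateman's solutions. Let $c_0=(\gamma/(p-1))^{1/(p-1)}$.

\begin{Proposition}\label{prop:limit}
There are $m,\mu\in(0,1/8)$, $s_1\in(0,1)$, a continuous nondecreasing function $z_0:(0,s_1]\to[1,3]$, and a smooth function $\alpha_*$ on
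\[ \cD=\{0<s\le s_1,\ z\ge z_0(s),\ y\in\R^d\} \]
such that:
\begin{enumerate}
\item[(i)] $\alpha_*=c_0s^{-p}\Theta_{\chi_*}+K(\alpha_*^p)$, where $\chi_*=\chi_m+\mu\chi_{1/4}$;
\item[(ii)] $\alpha_*\approx s^{-p}r^{-m}$, and $(s\pa_s)^i\alpha_*\in\cS(s^{-p}r^{-m})$ for all $i\ge0$;
\item[(iii)] after a translation and a scaling \eqref{eq:scal}, the closure of $Q^-$ lies in the interior of $\cD$, and $|\alpha_*-\alpha_\infty|\le\eta_0/2$ on it.
\end{enumerate}
\end{Proposition}

We will use complex values of $z$, replacing $z$ by $|z|$ in $r$ and $\pi_e$.

\begin{Lemma}\label{lem:Theta}
Uniformly for $0<m\le1/4$ and $|\arg\zeta|\le\pi/4$,
\[ \Theta_m=r^{-m}(1+O(m)),\qquad |\pa_\zeta^a\pa_y^b\Theta_m|\lesssim m\,r^{-m}\pi_{a+|b|/2}\quad\text{if }(a,b)\ne0. \]
\end{Lemma}

\begin{proof}
The region $|y'|\le4\sqrt r$ contributes $O(mr^{-m})$ to $\Theta_m$. Outside it, the integrand is $2m|S^{d-1}|^{-1}|y'|^{-d-2m}(1+O(\sqrt r/|y'|))$. This gives the first claim.

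Let $e=a+|b|/2$. Where $|\zeta|+|y-y'|^2\approx r+|y'|^2$, we differentiate the kernel and get $O(mr^{-m-e})$. There remains the region $|y'-y|\le\langle y\rangle/4$ when $|\zeta|\le\langle y\rangle^2$. We isolate it by a smooth cutoff and put $\pa_y^b$ on $\chi_m$ and on the cutoff. The result is $O(mr^{-m-e})$ for $a\le1$, and $O(mr^{-m-p-|b|/2}|\zeta|^{p-a})$ for $a\ge2$.
\end{proof}

Our approximate solutions are built from
\[ A(s,\Theta)=c_0s^{-p}\Theta\,(1-s^\gamma\Theta^{p-1})^{-\frac1{p-1}}, \]
which solves $A_s+pA/s=A^p$. Its derivatives are
\[ A_\Theta=c_0s^{-p}(1-s^\gamma\Theta^{p-1})^{-p'},\qquad A_{\Theta\Theta}=\frac{p\,s^\gamma\Theta^{p-2}}{1-s^\gamma\Theta^{p-1}}A_\Theta . \]
Let $\Theta=\Theta(sz,y)$ be such that $\Box(s^{-p}\Theta)=0$, that is, $\Theta_{sz}+\Delta_y\Theta=p\Theta_z/s$. Since $A_{s\Theta}=(pA^{p-1}-p/s)A_\Theta$, the function $\bar\alpha=A(s,\Theta)$ satisfies
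\begin{equation}\label{eq:res}
\pa_z\big(\pa_s\bar\alpha-J\Delta_y\bar\alpha-\bar\alpha^p\big)=A_{\Theta\Theta}\big(\zeta\Theta_\zeta^2+|\nabla_y\Theta|^2\big).
\end{equation}
The right side is quadratic in the derivatives of $\Theta$. This is the key to the construction.

To correct the error we use shrinking sectors, as in the abstract Cauchy--Kovalevskaya theorem \cite{N}. Given $z_0$ and a small $\iota>0$, let
\[ \Sigma_j(s)=\{z:\ |\arg(z-z_0(s)+\iota_j)|<\iota_j\},\qquad \iota_j=\iota(1+1/j),\quad 1\le j\le\infty. \]
Let $(\omega,\Omega)$ be either $(r^{-1/4},r^{-1/4})$ or $(mr^{-m}+r^{-1/8},r^{-m})$, with $m\le1/8$. For $f$ continuous, holomorphic in $z$ and vanishing at $z=\infty$, put
\[ \|f\|_{j,s}=\sup_{z\in\Sigma_j(s),\ y\in\R^d}\frac{|\pa_z^2f(s,z,y)|}{s^{2-p}\omega(r)\pi_2}. \]
By integration, $|\pa_zf|\lesssim s^{1-p}\omega r^{-1}\|f\|_{j,s}$ and $|f|\lesssim s^{-p}\Omega\|f\|_{j,s}$, uniformly in $m$. Hence
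\begin{equation}\label{eq:mult}
\|Vf\|_{j,s}\lesssim k\|f\|_{j,s}\quad\text{if}\quad|V|\le k,\ \ |\pa_z^aV|\le k\,s^a\pi_a\,\omega/\Omega\ \ (a=1,2).
\end{equation}

\begin{Lemma}\label{lem:iter}
Let $k(s)\gtrsim s^{\gamma-1}$ satisfy $k\lesssim s^{\gamma-1}$ for $s\le1/2$ and $\int_0^{s_1}k\lesssim1$. Suppose that, for all $j$ and $s$, the map $N(s,\cdot)$ is Lipschitz with constant $k(s)$ on the ball $\|\phi-\bar\phi\|_{j,s}\le c$. Suppose also that
\[ \bar\phi=\phi^{\rm lin}+K(N(\bar\phi)+\cR),\qquad\|\cR\|_{1,s}\le\delta k(s). \]
If $\delta$ is small, there is a solution to $\phi=\phi^{\rm lin}+KN(\phi)$ with $\|\phi-\bar\phi\|_{\infty,s}\le C\delta$. The constant $C$ and the smallness condition depend only on $n,p,\theta,\iota,c$ and the implied constants.
\end{Lemma}

\begin{proof}
Let $s'<s$, $z\in\Sigma_{j+1}(s)$ and $\varrho\ge0$. The disc with centre $z+\varrho$ and radius $c_\iota(\varrho+|z|/j^2)$ lies in $\Sigma_j(s')$. With $\varphi=r^{-\theta}\omega$, Cauchy's estimates give
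\[ |D^{\frac d2}\pa_z^2f(s',z+\varrho,y')|\lesssim s'^{\,\theta-p}\Big(\varrho+\frac{|z|}{j^2}\Big)^{-\frac d2}(\varrho+|z|)^{\theta-2}\varphi(1+s'|z|+|y'|^2)\|f\|_{j,s'} . \]
Insert this in \eqref{eq:U}, and apply Lemma~\ref{lem:avg} on dyadic ranges of $\varrho$, starting from $|z|/j^2$. We obtain
\begin{equation}\label{eq:loss}
\|U(s-s')f(s')\|_{j+1,s}\lesssim\log(j+1)\Big(\frac s{s'}\Big)^{p-\theta}\min\Big\{j^2,\frac s{s'}\Big\}^{\frac d2}\|f\|_{j,s'} .
\end{equation}
Let $\phi_0=\bar\phi$, $\phi_{j+1}=\phi^{\rm lin}+KN(\phi_j)$, and $I(s)=\int_0^sk\approx s^\gamma$. We claim that
\[ \|\phi_j-\phi_{j-1}\|_{j+1,s}\le C_j\delta I(s)^j. \]
For bounded $j$ this follows from \eqref{eq:loss} and $p-\theta<\gamma$. For large $j$, we bound the product of the two factors containing $s/s'$ by $C(I(s)/I(s'))^{j_0}$, with a fixed $j_0$. This gives $C_{j+1}\le CC_j\log(j+2)/(j+1-j_0)$. So $\sum C_jI(s_1)^j<\infty$. For small $\delta$, the iterates stay in the balls and converge.
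\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
We choose small parameters in the order $\eta,\iota,\mu,m$. Put
\[ \ell=1-s^\gamma,\qquad A_1=A(s,1),\qquad G=\ell^{-p'}=\exp\int_0^spA_1^{p-1},\qquad Y(z,y)=\frac{p-1}\gamma\Theta_{1/4}(z,y). \]
A convolution of radially decreasing functions is largest at the origin, so $|Y(z,y)|\le Y(\operatorname{Re}z,0)$. Also $Y_z(z,0)<0$ for $z>0$. Define
\[ s_1=1-\mu(Y(3,0)+\eta),\qquad z_0(s)=\min\{z\ge1:\ \mu(Y(z,0)+\eta)\le1-s\}. \]

\emph{Step 1: perturbing the background $A_1(s)$.} Here constants may depend on $\eta$ and $\iota$, but not on $\mu$, and $\omega=r^{-1/4}$. Let $\Theta=1+\mu\Theta_{1/4}$. When $1-s=O(\mu)$,
\begin{equation}\label{eq:near}
1-s^\gamma\Theta^{p-1}=\gamma\big(1-s-\mu Y(z,y)\big)+O(\mu^2).
\end{equation}
Thus, if $\iota$ is small compared with $\eta$, we have $\operatorname{Re}(1-s^\gamma\Theta^{p-1})\approx\ell\gtrsim\mu$ on $\Sigma_1(s)$. It follows that $|A(s,\Theta)|\approx A_1$ and $|z\pa_z\log A(s,\Theta)|\le C_\eta$. So $|\arg A(s,\Theta)|\le\pi/8$ for small $\iota$. Set
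\[ \bar\phi=\frac{A(s,\Theta)-A_1}{\mu G},\qquad N(\phi)=\frac{(A_1+\mu G\phi)^p-A_1^p}{\mu G}-pA_1^{p-1}\phi,\qquad \phi^{\rm lin}=c_0s^{-p}\Theta_{1/4}. \]
By Lemma~\ref{lem:Theta}, $\|\bar\phi\|_{1,s}\lesssim1$, and $\|\bar\phi-\phi^{\rm lin}\|_{1,s}\lesssim s^\gamma$ for $s\le1/2$. By \eqref{eq:res}, the residual $\cR=\pa_s\bar\phi-J\Delta_y\bar\phi-N(\bar\phi)$ satisfies $\|\cR\|_{1,s}\lesssim\mu s^{\gamma-1}/\ell$.

Apply Duhamel's formula from time $s'$ and let $s'\to0$. The initial term $U(s-s')(\bar\phi-\phi^{\rm lin})(s')$ vanishes in the limit, by \eqref{eq:loss}. So $\bar\phi=\phi^{\rm lin}+K(N(\bar\phi)+\cR)$. Moreover,
\[ \pa_\phi N=pA_1^{p-1}\Big(\Big(1+\frac{\mu s^p\phi}{c_0\ell}\Big)^{p-1}-1\Big),\qquad A_1^{p-1}\approx\frac{s^{\gamma-1}}\ell . \]
By \eqref{eq:mult}, Lemma~\ref{lem:iter} applies with $k=Cs^{\gamma-1}(1+\mu/\ell^2)$ and $\delta=C\sqrt\mu$. Let $\phi$ be the solution it gives, and let $\beta=\mu G\phi$. Removing the integrating factor $G$, we get
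\begin{equation}\label{eq:beta}
\beta=c_0\mu s^{-p}\Theta_{1/4}+K\big((A_1+\beta)^p-A_1^p\big),\qquad A_1+\beta=A(s,\Theta)(1+O(\sqrt\mu)).
\end{equation}

\emph{Step 2: producing the background.} The function $A_1$ does not decay in space, so we replace it by $A_m=A(s,\Theta_m)$. Halve $\iota$, fix $\mu$, and let $m\to0$. Now $\omega=mr^{-m}+r^{-1/8}$, and constants may depend on $\mu$ but not on $m$. Take
\[ \bar\phi=A_m+\beta,\qquad N(\phi)=\phi^p,\qquad\phi^{\rm lin}=c_0s^{-p}\Theta_{\chi_*}. \]
On sets where $r$ is bounded, $s^p(A_m-A_1)\to0$ uniformly. For large $r$, the bound $|\beta|\lesssim s^{-p}r^{-1/4}$ makes $\beta$ small compared with $|A_m|\approx s^{-p}r^{-m}$. Hence $|\bar\phi|\approx s^{-p}r^{-m}$ and $|\arg\bar\phi|\le\pi/4$. Also $\|\bar\phi\|_{1,s}\lesssim1$. By \eqref{eq:mult}, $N$ has Lipschitz constant $k=Cs^{\gamma-1}$.

As in Step 1, $\bar\phi=\phi^{\rm lin}+K(N(\bar\phi)+\cR)$, where $\cR$ is the sum of two terms. The first is the residual of $A_m$. By \eqref{eq:res} and Lemma~\ref{lem:Theta}, its second derivative in $z$ is $O(m^2s^{\gamma+1-p}r^{-pm}\pi_2)$, so its norm is $O(mk)$. The second is
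\[ \big((A_1+\beta)^p-A_1^p\big)-\big((A_m+\beta)^p-A_m^p\big). \]
Its second derivative in $z$ is $O(ks^{2-p}r^{-1/4}\pi_2)$, with a constant which tends to zero on sets where $r$ is bounded. So its norm is $o(k)$.

Lemma~\ref{lem:iter} now gives a solution $\alpha_*$ to (i). It is real for real $z$, it satisfies $|\alpha_*|\approx s^{-p}r^{-m}$, and $\alpha_*\to A_1+\beta$ locally uniformly as $m\to0$.

\emph{Step 3: proof of} (ii). Cauchy's estimates give \eqref{eq:S} for $b=0$. The last assertion of Lemma~\ref{lem:K}, applied to (i), gives it for all $b$ by induction. The derivatives in $s$ follow from $s\pa_s\alpha_*=sJ\Delta_y\alpha_*+s\alpha_*^p$, since $sJ\Delta_y$ preserves the class by \eqref{eq:int}.

\emph{Step 4: proof of} (iii). Put the origin at $(1-\mu Y(2,0)-2\mu\eta,\,2,\,0)$, and use \eqref{eq:scal} with $L=\mu\eta$ and $h=\eta/|Y_z(2,0)|$. On the closure of $Q^-$, with $t'=s'-z'\le0$,
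\[ 1-s-\mu Y(z,y)=\mu\eta\,(2-t'+O(\eta)), \]
and the same holds with $Y(z,0)$ in place of $Y(z,y)$. So this set is interior to $\cD$. By \eqref{eq:near} and \eqref{eq:beta}, the rescaled $\alpha_*$ equals $\alpha_\infty(t')$ there, up to an error $O(\eta)+O_\eta(\sqrt\mu)+o_{m\to0}(1)$.
\end{proof}

\section{The initial data}\label{sec:data}

In this section $\kappa=1$, the initial time is $t=2$, and we work in $\{s\ge1,\ z\ge0\}$. All sources and approximate solutions vanish for $w\ge1$. For $w<1$ let
\[ F_0=e^{-\frac1{1-w}},\qquad H=F_0^{(1+p)/2},\qquad g_{00}=s^{-\frac d2}(\sigma^2+w)F_0 . \]
Here $\sigma>0$ is a small constant. Integrating $g_{00}$ along the lines $s+z=\text{const}$, starting from $z=1$, we obtain for $t\ge2$ a free wave $v$ with $(\pa_s-\pa_z)v=g_{00}$.

We modify $g_{00}$ so that it vanishes on a prescribed subset of $\{z=0\}$. On this hyperplane, with coordinates $(s,y)\in\R^n$, let $B$ be the ball of radius $\sigma$ centred at $(s_0,0)$, where $s_0=2+10\sigma$. For small $\lambda>0$ let
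\[ P=\{|y|\le\sigma/4,\ \ |s-s_0|\le\lambda\chi_*(y/\lambda)\}. \]
This set lies in the interior of $\frac12B$.

Let $\varrho_\sigma\ge0$ be the dilation by $\sigma$, with integral one, of a smooth radial function supported in $\{3\le|(s,y)|\le4\}$. For $\phi\in C_c^\infty(B)$, Newton's theorem shows that $\Psi=\Delta_{s,y}^{-1}(\phi-\phi*\varrho_\sigma)$ is supported in $5B$. Let $v=U^\flat(z)\pa_s\Psi$, where $U^\flat$ is \eqref{eq:U} with the roles of $s$ and $z$ exchanged. Then $v$ is a free wave, smooth up to $z=0$, and $(\pa_s-\pa_z)v=\Delta_{s,y}\Psi$ on $z=0$.

Let $\cC\phi$ be the product of $(\pa_s-\pa_z)v$ and a smooth cutoff in $t$, equal to $1$ for $t\ge2$ and to $0$ for $t\le2-\sigma$. Then $\cC\phi$ is supported within distance $C\sigma$ of the centre of $B$, and
\begin{equation}\label{eq:control}
\cC\phi|_{z=0}=\phi-\phi*\varrho_\sigma,\qquad \phi*\varrho_\sigma=0\ \text{ on }B.
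\end{equation}

Let $\vartheta_0$ be a smooth cutoff at scale $\sigma$, vanishing exactly on $\frac12\overline B$ and equal to $1$ outside $\frac34B$. With $E(x)=e^{-1/x}1_{x>0}$, define $\vartheta_P$ by
\[ 1-\vartheta_P=\vartheta_0+c_\lambda(1-\vartheta_0)\Big(E\big(|y|^2-\tfrac{\sigma^2}{16}\big)+E\big((s-s_0)^2-\lambda^2\chi_*(y/\lambda)^2\big)\Big). \]
Take $c_\lambda>0$ so small that $0\le\vartheta_P\le1$, and that the derivatives of $\vartheta_P$ up to a large fixed order are bounded independently of $\lambda$. Then $\{\vartheta_P=1\}=P$. Put
\[ g_0=g_{00}-\cC(\vartheta_Pg_{00}|_{z=0}),\qquad\bar g=g_0|_{z=0}. \]
By \eqref{eq:control}, $\bar g\ge0$, and in $\{w<1\}$ it vanishes exactly on $P$.

By scaling, the correction is $O(\sigma^2)$ and its gradient is $O(\sigma)$, whereas $\pa_zg_{00}\gtrsim1$ on its support. We fix $\sigma$ so small that $\pa_zg_0\gtrsim1$ there. Then $g_0>0$ in $\{w<1\}$ except on $P$, and $g_0=g_{00}$ for $s\ge3$. Near $P$,
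\begin{equation}\label{eq:flat}
g_0\approx\bar g+z,\qquad|\pa_{s,y}^\beta\bar g|\lesssim\bar g^{1-\eta}\quad\text{for all $\beta$ and all }\eta>0.
\end{equation}
The function $\pa_zg_0$ is Lipschitz uniformly in $\lambda$. In the rest of this section, constants may depend on $\lambda$.

Nonlinear corrections would move the zero set, so we readjust the data at each step. Let $\vartheta(s)$ be a smooth cutoff, vanishing near $s=1$ and equal to $1$ for $s\ge2$. Let $\vartheta_1\in C_c^\infty(B)$ equal $1$ on $\frac12B$, and put
\[ \mathcal Tf=K_1f-\cC(\vartheta_1K_1f|_{z=0}). \]
Then $\mathcal Tf=0$ on $\frac12B$, and $\mathcal Tf=K_1f$ for $s\ge3$. Let $\cG$ be the space of functions on $\{1\le s\le8,\ z>0\}$ which satisfy
\[ |\pa_z^a\pa_{s,y}^\beta f|\lesssim(1+z^{\theta-a})H\quad\text{for all }a,\beta, \]
and which are smooth up to $z=0$ for $s\le2+\sigma$. We give it the corresponding seminorms.

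\begin{Lemma}\label{lem:G}
For $s\le8$ define $f_0=\eps^p\vartheta g_0^p$ and
\begin{equation}\label{eq:scheme}
\alpha_j=\eps g_0+\mathcal Tf_j,\qquad f_{j+1}=\vartheta\alpha_j^p.
\end{equation}
For each $j$ and small $\eps$ we have $\alpha_j\approx\eps g_0$. The functions $\eps^{-p}f_j$, $\eps^{-p}\mathcal Tf_j$ and $\eps^{-p-(j+1)(p-1)}(f_{j+1}-f_j)$ are bounded in $\cG$.
\end{Lemma}

\begin{proof}
By \eqref{eq:U}, and \eqref{eq:basic} with $\varphi=1$, the map $f\mapsto K_1(\vartheta f)$ is bounded on $\cG$. Traces of elements of $\cG$ on $z=0$ are smooth, so $f\mapsto\mathcal T(\vartheta f)$ is bounded too. By induction, it suffices to show that $\phi\mapsto(g_0+\phi)^p$ is bounded and Lipschitz with values in $\cG$, for small $\phi\in\cG$ vanishing on $\frac12B$. Put $g=g_0+\phi$.

Away from $P$ we have $g\approx F_0$, and the derivatives of $g$ are $O(F_0^{1-\eta})$. This suffices, since $p>(1+p)/2$.

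Near $P$ we have $|\pa_{s,y}^\beta\phi|\lesssim z$. By \eqref{eq:flat}, $g\approx\bar g+z$ and $|\pa_{s,y}^\beta g|\lesssim g^{1-\eta}$. Consider a term of $\pa_z^a\pa_{s,y}^\beta g^p$ in which $l$ factors carry $a_1,\dots,a_l\ge1$ derivatives in $z$. It is bounded by
\[ Cg^{p-l-\eta}\prod_{i=1}^l(1+z^{\theta-a_i}), \]
with $\eta>0$ arbitrarily small. This is $O(1+z^{\theta-a})$ if $l\le1$, and $O(z^{p-a-\eta})$ if $l\ge2$. The same computation applies to $g^{p-1}\phi'$, which gives the Lipschitz bound.
\end{proof}

We now compute the emitted wave. Let
\[ M_0=s^{-p}r^{p-\frac d2},\qquad\psi(y)=\int1_P(s,y)\,\pa_zg_0(s,0,y)^p\,ds,\qquad C_p=\frac{\Gamma(d/2-p)}{4^p\pi^{d/2}\Gamma(-p)}. \]
Note that $C_p>0$, since $1<p<2$.

\begin{Lemma}\label{lem:emit}
We have $K_1(\vartheta g_0^p)\in\cS(M_0H)$. On the set $\{r\le\nu s\}$,
\[ K_1(\vartheta g_0^p)-C_ps^{-p}\Theta_\psi\in o(1)\cS(M_0)\qquad\text{as }\nu\to0. \]
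\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:G} we may take $s\ge8$. By \eqref{eq:int} it suffices to estimate the derivatives of $K(\vartheta g_0^p)$ with $a\ge2$. Note that $r\lesssim s$ on the support. Split $\vartheta g_0^p=f'+f''$ by a smooth cutoff, with $s\le4$ on the support of $f'$ and $s\ge3$ on that of $f''$.

We have $|\pa_z^a\pa_s^i\pa_y^bf''|\lesssim s^{-pd/2-|b|/2}H$, and $|y|^2\le4s$ on the support. Distributing the $y$-derivatives as in Lemma~\ref{lem:K}, and using $p>p_G$, we get
\[ |\pa_z^a\pa_s^i\pa_y^bKf''|\lesssim s^{-\frac{|b|}2}H\int_3^ss'^{\,-\frac{pd}2}\Big(\frac{s'}s\Big)^{\frac d2}ds'\lesssim s^{-\frac d2-\frac{|b|}2}H. \]
Since $s^{-d/2}=(r/s)^{d/2-p}M_0$, this term is negligible.

The computation in Lemma~\ref{lem:G}, with $\phi=0$, gives $|\pa_z^a\pa_s^if'|\lesssim z^{p-a-i/2}H$ for $a\ge2$. In \eqref{eq:U} we now have $|y'|\le4$, $s-s'\approx s$, and $z':=z+|y-y'|^2/(4(s-s'))\lesssim r/s$. Put all the $y$-derivatives on the kernel. With $e=a+i+|b|/2$,
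\begin{align*}
|\pa_z^a\pa_s^i\pa_y^bKf'|&\lesssim\Big(\frac rs\Big)^{\frac i2}Hs^{a+i-p}\int_{|y'|\le4}(sz+|y-y'|^2)^{p-\frac d2-e}dy'\\
&\lesssim\Big(\frac rs\Big)^{\frac i2}\Big(\frac{sz}r\Big)^{p-\theta}HM_0\,s^{a+i}\pi_e .
\end{align*}
This proves the first claim. The function $s^{-p}\Theta_\psi$ satisfies the same bound on $\{r\le s\}$, without $H$. So the terms with $i\ge1$, and with them $J\pa_sKf'$, are negligible as $\nu\to0$. So is the region where $sz/r$ is small.

In the remaining region $z'\approx r/s\to0$. For $l\ge2$, as $z'\to0$,
\[ z'^{\,l+\frac d2-p}D^{l+\frac d2}f'(s',z',y')\longrightarrow\frac{\Gamma(l+d/2-p)}{\Gamma(-p)}\,1_P(s',y')\,\pa_zg_0(s',0,y')^p, \]
pointwise and boundedly in $(s',y')$. Indeed, $g_0$ is $z$ times a smooth positive function over $P$, and $g_0^p$ is smooth in $z$ elsewhere. Dominated convergence in \eqref{eq:U} gives the second claim.
\end{proof}

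\section{Proof of Theorem~\ref{thm:blow}}\label{sec:proof}

\subsection*{Scaling}
Let $\bar c=\pa_zg_0(s_0,0,0)$ and $\rho=\sigma/(4\lambda)$. Define $L$ and $h$ by
\[ c_0L^{-\frac1{p-1}}=2C_p\bar c^{\,p}\lambda^{1+2p}\eps^pL^{-p},\qquad h=\lambda^2/L. \]
Thus $L=C_\lambda\eps^{-p(p-1)/\gamma}$. From now on the variables of Section~\ref{sec:data} carry a hat, and $(s,z,y)$ are the variables rescaled by \eqref{eq:scal}. So $\kappa=h/L$, and $K_1$ becomes $K_\kappa$. The functions $F_0$ and $H$ are evaluated at $\hat w=hw$, and $g$ denotes the rescaled $\eps g_0$.

We work on $\cD$, and we let first $\eps\to0$ and then $\lambda\to0$. The notation $o(1)$ refers to this iterated limit. Implied constants are independent of both parameters once $\eps$ is small in terms of $\lambda$, unless they carry the subscript $\lambda$.

The rescaled form of $\eps^pC_p\hat s^{-p}\Theta_\psi$ is $c_0s^{-p}\Theta_{\chi^\lambda}$, where
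\[ \chi^\lambda(y)=\frac{\psi(\lambda y)}{2\lambda\bar c^{\,p}}\approx\chi_*(y)1_{|y|\le\rho},\qquad\chi^\lambda\to\chi_*\ \text{ pointwise.} \]
Define
\begin{gather*}
M=s^{-p}r^{-m}(1+r/\rho^2)^{m+p-\frac d2},\qquad\hat M=L^{\frac1{p-1}}\eps\,\hat s^{-\frac d2},\\
\delta=s^{\gamma_0}w^{-\gamma_1},\qquad\gamma_1=\min\{\gamma_0,m(p-1)/2\}.
\end{gather*}
The function $s^pM$ is admissible. The function $\delta\le1$ is nondecreasing toward the future, and the sets $\cD\cap\{\delta\ge c\}$ are compact.

All our sources and approximate solutions are supported where $s\ge1/L$ and $w\le1/h$. There $\kappa r\lesssim s^2$ and $hr\lesssim s$, so $\hat w\in\cS(1)$. Using $r\ge sw$ and $p>p_G$, we also have there
\begin{equation}\label{eq:delta}
sM^{p-1}\lesssim\delta^2,\qquad s\hat M^{p-1}\le\eps^{p-1}\le\delta^4,\qquad M\approx_\lambda\eps^{p-1}(\hat r/\hat s)^{p-\frac d2}\hat M .
\end{equation}
Moreover,
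\begin{equation}\label{eq:lin}
s^{-p}\Theta_{\chi^\lambda}\approx M,\qquad s^{-p}\Theta_{\chi^\lambda}\in\cS(M).
\end{equation}
For $r\ge100\rho^2$ this holds because $sz+|y-y'|^2\approx r$ on the support of $\chi^\lambda$. For $r\le100\rho^2$, the upper bounds follow from Lemma~\ref{lem:Theta} and, for $a\ge2$, from \eqref{eq:basic} with $s'=0$ and $\varphi=r^{-p-m}$. The lower bound comes from the region $|y'|\le\min\{\sqrt r,\rho\}$.

\subsection*{Approximate solutions}
Let $\vartheta_2$ be a smooth cutoff, equal to $1$ on $[0,1]$ and supported in $[0,2]$. Put
\[ f_*=(1-\vartheta_2(\rho s))\,\vartheta_2(r/\rho)\,\alpha_*^p. \]
By Proposition~\ref{prop:limit}, $f_*\in\cS(\delta^2MH/s)$, and $\alpha_*^p-f_*\in o(1)\cS(\delta s^{-1-p}r^{-m})$ in the class with $\kappa=0$. By Lemma~\ref{lem:K}, $K_\kappa f_*\in\cS(\delta MH)$, and $K_\kappa f_*\to K\alpha_*^p$ locally uniformly together with the derivatives in \eqref{eq:S}.

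We run the scheme \eqref{eq:scheme} from $f_0=\vartheta g^p+f_*$. For $\hat s\le8$ this is the sequence of Lemma~\ref{lem:G}, which is defined for all $\hat z>0$. For $\hat s\ge3$ we have $\alpha_0-g=K_\kappa(\vartheta g^p)+K_\kappa f_*$. We split this range into
\[ Z_1=\{\hat r\le\eps^{(p-1)/d}\hat s\} \]
and its complement $Z_2$. Any compact subset of $\cD$ lies in $Z_1$ for small $\eps$, and $s/w\to0$ uniformly on $Z_2$.

By Lemma~\ref{lem:emit} and Proposition~\ref{prop:limit}(i), $\alpha_0\to\alpha_*$ locally uniformly with these derivatives. Furthermore,
\begin{equation}\label{eq:zones}
\alpha_0-g\in\cS(M)\ \text{ and }\ \alpha_0-g\approx M\ \text{ on }Z_1,\qquad\alpha_0-g\in\cS(C_\lambda MH)\ \text{ on }Z_2 .
\end{equation}
The lower bound on $Z_1$ follows from \eqref{eq:lin} where $\delta$ is small, and from the convergence to $\alpha_*$ elsewhere.

On $Z_1$ we have $g\in\cS(\hat M)$ and $g\approx\hat M$. On $Z_2$ we have $g\approx\hat MF_0$, and $M\le C_\lambda\eps^{(p-1)/2}\hat M$ by \eqref{eq:delta}. Hence, for $0\le\xi\le1$ and $\phi\in o(1)\cS(MH)$,
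\begin{equation}\label{eq:V}
\big(g+\xi(\alpha_0-g+\phi)\big)^{p-1}\in\cS(\delta^2/s)\ \text{ on }Z_1,\qquad\in\cS(\eps^{p-1}/s)\ \text{ on }Z_2 .
\end{equation}
We claim that, for every $j\ge0$,
\begin{equation}\label{eq:gain}
f_{j+1}-f_j\in o(1)\cS(\delta^{j+1}MH/s).
\end{equation}
For $\hat s\le8$ this follows from Lemma~\ref{lem:G} and $\eps^{p-1}\le\delta^4$. Let $\hat s\ge3$.

By \eqref{eq:zones} and \eqref{eq:V}, the function $f_1-f_0=\alpha_0^p-g^p-f_*$ belongs to $\cS(\delta^2MH/s)$. It tends to zero, with its derivatives, on each set $\{\delta\ge c\}$. This proves the case $j=0$.

If \eqref{eq:gain} holds up to $j-1$, then Lemma~\ref{lem:K} gives
\[ \alpha_j-\alpha_{j-1}=K_\kappa(f_j-f_{j-1})\in o(1)\cS(\delta^jMH). \]
The mean value formula and \eqref{eq:V} then give \eqref{eq:gain} for $j$.

In particular, $\alpha_j\to\alpha_*$ locally uniformly for each $j$. For $\hat t\ge2$ we have $\alpha_j=(\kappa\pa_s-\pa_z)\bar u_j$, where $\bar u_j$ is $JKf_j$ plus free waves. So $\Box\bar u_j=f_j$.

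\subsection*{The exact solution}
Let $\tau=s-\kappa z=\hat t/L$. Fix $\eta'>0$ so small that the compact set in Proposition~\ref{prop:limit}(iii) lies, for small $\eps$, in
\[ \cD'=\{2/L\le\tau\le s_1-\eta',\ \ z\ge z_0(\tau+\eta')\}. \]
This is a past set, and its slices $\tau=\text{const}$ are half-spaces. For small $\eps$, its part where $\hat w\le1$ lies in $\cD$, and $s\approx\tau$ there. Let $\pa$ stand for the derivatives $\pa_y$ and $\pa_z+\kappa\pa_s$ along the slices. Put
\[ \Lambda=(1-\hat w)\,s/w\le1, \]
which is nondecreasing toward the future.

There is $C_0$, independent of $j$, such that where $\hat w<1$
\begin{equation}\label{eq:crude}
\alpha_j\gtrsim\Lambda^{C_0}F_0,\qquad|\pa^\beta\alpha_j|\lesssim\Lambda^{-C_0|\beta|}\alpha_j,\qquad\alpha_j^{p-1}\lesssim\tau^{2\gamma_0-1}.
\end{equation}
For $\hat s\ge3$ this follows from \eqref{eq:zones}, \eqref{eq:V} and $M\gtrsim w^{p-d/2}$. For $\hat s\le3$ it follows from Lemma~\ref{lem:G}, since $\hat z\ge h$ and $\Lambda\le3/L$. Outside $Z_1$, constants depending on $\lambda$ are absorbed by powers of $\Lambda$ or of $\eps$.

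For functions supported in $\hat w\le1$, define on each slice
\[ \|\phi\|_\tau=\sum_{|\beta|\le2n}\big\|\Lambda^{C_0|\beta|-N}F_0^{-1}\pa^\beta\phi\big\|_{L^2},\qquad N>2nC_0. \]
The weights are nonincreasing toward the future. So, if $\tilde u$ has zero data at $\tau=2/L$, the energy inequality gives
\begin{equation}\label{eq:energy}
\|(\kappa\pa_s-\pa_z)\tilde u\|_\tau\lesssim\int_{2/L}^\tau\|\Box\tilde u\|_{\tau'}\,d\tau'.
\end{equation}
The derivatives of $\log\Lambda$ and $\log F_0$ are bounded by powers of $1/\Lambda$. We fix $N$ so large that Sobolev's inequality and \eqref{eq:crude} give $|\pa^\beta\phi|\lesssim\alpha_j\|\phi\|_\tau$ for $|\beta|\le n$.

For $\phi$ and $\phi'$ of small norm we then have
\begin{equation}\label{eq:lip}
\|(\alpha_j+\phi)^p-(\alpha_j+\phi')^p\|_\tau\lesssim\tau^{2\gamma_0-1}\|\phi-\phi'\|_\tau .
\end{equation}
Indeed, the difference is $\alpha_j^{p-1}\Phi(\phi/\alpha_j,\phi'/\alpha_j)(\phi-\phi')$, with $\Phi$ smooth near the origin. After differentiation, at most one of the factors $\phi$, $\phi'$, $\phi-\phi'$ carries more than $n$ derivatives. We estimate a factor of highest order in $L^2$ and the others pointwise. Derivatives falling on $\alpha_j$ are paid for by the weight $\Lambda^{C_0|\beta|}$.

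We have $\delta\le(s/w)^{\gamma_1}$, and $H/F_0$ vanishes to infinite order at $\hat w=1$. By \eqref{eq:gain} we may therefore fix $j$ so large that $\sup_\tau\|f_{j+1}-f_j\|_\tau=o(1)$. By \eqref{eq:energy} and \eqref{eq:lip}, the problem
\[ \Box\tilde u=(\alpha_j+\phi)^p-\alpha_j^p+(f_{j+1}-f_j),\qquad\phi=(\kappa\pa_s-\pa_z)\tilde u, \]
with zero data, is solved by contraction in the norm $\sup_\tau e^{-C\tau^{2\gamma_0}}\|\phi\|_\tau$. The solution satisfies $\sup_\tau\|\phi\|_\tau=o(1)$.

Thus $u=\bar u_j+\tilde u$ is a $C^2$ solution to \eqref{eq:null} on $\cD'$, and $\alpha=\alpha_j+\phi\to\alpha_*$ uniformly on the compact set of Proposition~\ref{prop:limit}(iii).

\subsection*{Conclusion}
Fix $\lambda$ small enough, and let $\eps$ be small. After the change of variables in Proposition~\ref{prop:limit}(iii), we have $\kappa\le\eta_0$ and $|\alpha-\alpha_\infty|\le\eta_0$ on $Q^-$. The set $Q$ corresponds to times $2<\hat t<CL$. By Lemma~\ref{lem:test}, no weak solution on this time interval agrees with $u$ on $\cD'$.

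The data of $u$ are those of $\bar u_j$ on the half-space $\{\hat t=2,\ \hat z\ge0\}$. In the original variables they are supported in a fixed compact set. By Lemma~\ref{lem:G}, they are smooth up to the boundary and $O(\eps)$ in every $C^k$ norm. We extend them across the boundary by a bounded extension operator with a cutoff. A translation and a fixed dilation complete the proof. \qed

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
By the symmetries of the equation, Theorem~\ref{thm:blow} holds for any ball and any half-space whose boundary passes through its centre. For the first claim, add to the given data a small pair of this kind, for a half-space disjoint from their support.

For the second claim, take distinct unit vectors $\omega_k$, each isolated in the sequence. Choose disjoint balls $B_k$ centred at $\omega_k$, so small that $\{x\cdot\omega_k\ge1\}$ meets no $B_l$ with $l\ne k$. In $B_k$ take data $\phi_k$ from Theorem~\ref{thm:blow}, for this half-space, with $\|k\phi_k\|_{C^k}\le2^{-k}$. Then $(u_0,u_1)=\sum_kk\phi_k$ has the required property.
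\end{proof}

\section{Proof of Theorem~\ref{thm:global}}\label{sec:global}

Again $d=n-1$. We distinguish two cases.

\emph{Case A: $p>d/2$ and $p>p_G$.} Take $n/2<\varsigma<p+1/2$ and $\nu=d/2$.

\emph{Case B: $5\le n\le7$ and $\max\{p_*,(n-2)/2\}<p\le d/2$.} Since $p>1/(p-1)$, we may take
\[ \max\Big\{\frac d2,\ \frac12+\frac1{p-1}\Big\}<\varsigma<p+\frac12,\qquad\nu=\varsigma-\frac12. \]
Then $\varsigma<n/2$. Fix $q>2$ with $\varsigma>n/2-1/q$, and note that $p-1<q$.

In both cases $\nu(p-1)>1$. Write $X=X^\varsigma$.

\begin{Lemma}\label{lem:comp}
For real $f$ we have $\||f|^p\|_X\lesssim\|f\|_{L^\infty}^{p-1}\|f\|_X$.
\end{Lemma}

\begin{proof}
Kateb's theorem \cite{K} (see also \cite{BS}) states that
\[ \||f|^p\|_{H^\varsigma(\R)}\lesssim\|f\|_{L^\infty}^{p-1}\|f\|_{H^\varsigma(\R)},\qquad p>1,\quad0<\varsigma<p+1/2, \]
for real $f$. By localization, it also holds on the circle.

Let $Z$ run over the fields $\pa_i$ and $x_i\pa_j-x_j\pa_i$. Then $\|f\|_X^2\approx\sum_Z\|(1-Z^2)^{\varsigma/2}f\|_{L^2}^2$. For the rotations, this follows on each space of spherical harmonics from $\sum Z^2=\Delta_{S^{n-1}}$ and Jensen's inequality. Each term in the sum is an integral of squared $H^\varsigma$ norms over the orbits of $Z$, which are lines or circles. We apply Kateb's estimate on each orbit.
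\end{proof}

Let $\chi_R$, $R=1,2,4,\dots$, be a smooth radial partition of unity with $\langle x\rangle\approx R$ on the supports. Let $\tilde\chi_R$ be similar cutoffs with $\tilde\chi_R\chi_R=\chi_R$. With $|D|=\sqrt{-\Delta}$, put
\[ \Pi_N=\vartheta_2(|D|/N)\,\vartheta_2\big(\sqrt{-\Delta_{S^{n-1}}}/N\big). \]
Let $f_1=\Pi_1f$, and $f_N=(\Pi_N-\Pi_{N/2})f$ for dyadic $N\ge2$. Then $\|f_N\|_{L^2}\lesssim N^{-\varsigma}\|f\|_X$.

Bernstein's inequality on the sphere and the trace inequality give
\begin{equation}\label{eq:bern}
\|\tilde\chi_R\Pi_Nf\|_{L^\infty}\lesssim R^{-d/2}N^{n/2}\|f\|_{L^2}.
\end{equation}
Summing over dyadic $N$, we get $\|\tilde\chi_Rf\|_{L^\infty}\lesssim R^{-\nu}\|f\|_X$ in Case A. In Case B we get the same bound for $\tilde\chi_R\Pi_Rf$, and the remaining part is handled by the next lemma.

\begin{Lemma}\label{lem:str}
In Case B, $\|\tilde\chi_R(1-\Pi_R)e^{it|D|}f\|_{L^q_tL^\infty_x}\lesssim R^{1/q-\nu}\|f\|_X$.
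\end{Lemma}

\begin{proof}
Let $T(t)=\tilde\chi_Re^{it|D|}\Pi_{2N}$. The angular cutoff is uniformly bounded on $L^\infty$. So \eqref{eq:bern} and the usual dispersive estimate give
\[ \|T(t)T(t')^*\|_{L^1\to L^\infty}\lesssim N^n\min\{R^{-d},(N|t-t'|)^{-d/2}\}. \]
The $L^{q/2}$ norm of the right side in $t$ is $CN^nR^{-d}(R^2/N)^{2/q}$. By Young's inequality and the $TT^*$ argument,
\[ \|\tilde\chi_Re^{it|D|}f_N\|_{L^qL^\infty}\lesssim N^{n/2-1/q-\varsigma}R^{2/q-d/2}\|f\|_X . \]
We sum over $N>R$.
\end{proof}

Define
\[ \|f\|_Y=\|f\|_{L^\infty X}+\sup_RR^{-\frac12}\|\tilde\chi_Rf\|_{L^2X}+\sup_RR^{\nu-\frac1q}\|\tilde\chi_R(1-\Pi_R)f\|_{L^qL^\infty}, \]
omitting the last term in Case A. If $u_{tt}-\Delta u=F+\sum_R\chi_RF_R$, then
\begin{equation}\label{eq:LE}
\|u_t\|_Y\lesssim\|u_0\|_{X^{\varsigma+1}}+\|u_1\|_X+\|F\|_{L^1X}+\sum_RR^{\frac12}\|F_R\|_{L^2X}.
\end{equation}
With $L^2$ in place of $X$, the bound for the first two terms of the norm is the standard local energy estimate \cite{KSS,MS,HWY}. It extends to $X$ by commuting with the fields $Z$ and interpolating. The bound for the third term follows from Lemma~\ref{lem:str}, the dual local energy estimate
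\[ \Big\|\int e^{-it|D|}\chi_RF_R\,dt\Big\|_X\lesssim R^{\frac12}\|F_R\|_{L^2X}, \]
and the Christ--Kiselev lemma \cite{CK}, which applies since $q>2$.

Let $\|f\|_Y\le\eps$, and put $a_R(t)=\|\tilde\chi_Rf(t)\|_{L^\infty}$. Let $E_R$ be the set of times where $a_R>C\eps R^{-\nu}$, with $C$ large. In Case A it is empty. In Case B, Chebyshev's inequality gives
\[ \int_{E_R}a_R^{p-1}\,dt\lesssim\eps^{p-1}R^{1-\nu(p-1)}. \]
Write $|f|^p=\sum_R\chi_R|\tilde\chi_Rf|^p$. We put the times in $E_R$ into $F$, and the other times into $F_R$. By Lemma~\ref{lem:comp}, the source terms in \eqref{eq:LE} are then bounded by
\begin{equation}\label{eq:sum}
C\eps^p\sum_RR^{1-\nu(p-1)}\lesssim\eps^p .
\end{equation}
So, for small data, the time derivatives of the Picard iterates remain in a ball of radius $\eps$ in $Y$.

The same splitting, applied to $||f|^p-|f'|^p|\lesssim(|f|+|f'|)^{p-1}|f-f'|$, shows that the iteration is a contraction in the energy and local energy norms at the $L^2$ level. The limit $u$ is a global finite energy solution with $\|u_t\|_Y\lesssim\eps$. In Case A, $u_t$ is bounded. In Case B, $u_t\in L^q_{\rm loc}L^\infty$, because $\sum_RR^{1/q-\nu}<\infty$. Hence $u$ is a strong solution. \qed

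\begin{Remark}
Let $n=5$ and $3/2<p<p_*$. For compactly supported data and times up to $T$, only $R\lesssim1+T$ occurs in \eqref{eq:sum}. So the argument of Case B, with $2<\varsigma<p+1/2$, gives a strong solution on $[0,T]$ for data which are small in terms of $T$. In dimension five, Theorem~\ref{thm:blow} therefore describes the blow-up of a strong solution which exists for a long time.
\end{Remark}

\end{document}
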